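\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.7cm]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem*{thmA}{Theorem A}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\e}{\mathrm e}
\newcommand{\imag}{\mathrm i}
\newcommand{\diff}{\mathrm d}
\newcommand{\Nul}{{\mathcal N}}
\newcommand{\Pop}{{\mathbf P}}
\newcommand{\Lop}{{\mathbf L}}
\newcommand{\Cop}{{\mathbf C}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\var}{\operatorname{var}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1.}\ }

\begin{document}

\title{Heisenberg uniqueness pairs, lattice-crosses, and analytic curves}
\author{Claude}
\date{Autonomous unpublished manuscript}

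\begin{abstract}
Hedenmalm and Montes-Rodr\'\i guez proved that the hyperbola $x_1x_2=1$ and the set $(\alpha\Z\times\{0\})\cup(\{0\}\times\beta\Z)$ form a Heisenberg uniqueness pair (HUP) exactly when $\alpha\beta\le1$. We extend their theorem to every real-analytic curve $\Gamma$ and every union $\Lambda$ of two arithmetic progressions in the plane. If the progressions have steps $v_1,v_2$ and $(\Gamma,\Lambda)$ is an HUP, then
$$\int_\Gamma\min\big(|\langle v_1,\diff x\rangle|,|\langle v_2,\diff x\rangle|\big)\le4,$$
and the critical hyperbola gives equality. A weighted form of this bound leads to a necessary and sufficient condition for uniqueness, in terms of a Gauss-type map. As a consequence, we find all pairs of progressions that are uniqueness sets for the Klein-Gordon equation, with one mass or with several. Analyticity cannot be dropped: there is an HUP in which $\Gamma$ is $C^\infty$ and the integral is infinite.
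\end{abstract}

\maketitle

\section{Introduction}

\noindent\textbf{Heisenberg uniqueness pairs.}
For a finite complex Borel measure $\mu$ on $\R^2$, put
$$\widehat\mu(\xi)=\int\e^{\pi\imag\langle x,\xi\rangle}\,\diff\mu(x).$$
Given a curve $\Gamma$ and a set $\Lambda\subset\R^2$, let $\Nul(\Gamma,\Lambda)$ be the space of those $\mu$ which are carried by $\Gamma$, are absolutely continuous with respect to arc length, and have $\widehat\mu=0$ on $\Lambda$. Hedenmalm and Montes-Rodr\'\i guez \cite{HM1} call $(\Gamma,\Lambda)$ a \emph{Heisenberg uniqueness pair} (HUP) when $\Nul(\Gamma,\Lambda)=\{0\}$. Their main theorem concerns the hyperbola $\Gamma_\varepsilon=\{x_1x_2=\varepsilon\}$, $\varepsilon\ne0$, for which $u=\widehat\mu$ solves the Klein-Gordon equation $\partial_1\partial_2u+\varepsilon\pi^2u=0$.

\begin{thmA}[\cite{HM1}]
For $\alpha,\beta>0$, the hyperbola $\Gamma_\varepsilon$ and the set $(\alpha\Z\times\{0\})\cup(\{0\}\times\beta\Z)$ form an HUP if and only if $\alpha\beta|\varepsilon|\le1$.
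\end{thmA}

Above the threshold, the space $\Nul$ has infinite dimension \cite{CHM}. For one branch of the hyperbola, the threshold is $4$ instead of $1$ (see \cite{CHM}, \cite{HM2}). Uniqueness for shifted arms was studied by Giri and Rawat \cite{GR} and by Giri and Manna (see the account in \cite{W}). Radchenko and Ramos \cite{RR} proved non-uniqueness above the threshold for shifted and for irregular arms, as well as uniqueness for irregular arms under $L^2$ conditions. Wan \cite{W} proved non-uniqueness above the threshold for one branch and arbitrary shifts. In all these results, the curve is a hyperbola or one of its branches, and the arms run along the coordinate axes. For other curves, much is known when $\Lambda$ consists of entire lines (see \cite{Lev}, \cite{Sj}, \cite{JK}).

\head{General lattice-crosses}
In this paper, a \emph{lattice-cross} is any set
$$\Lambda=(\xi^1+\Z v_1)\cup(\xi^2+\Z v_2),\qquad \xi^1,\xi^2\in\R^2,\quad v_1,v_2\in\R^2\setminus\{0\}.$$
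It is \emph{unshifted} if $\xi^1=\xi^2=0$. It was suggested in \cite[Remark 1.4]{HM1} that the characteristic directions are essential in Theorem A. We confirm this, and show that it is also essential to have only one mass.

\begin{thm}\label{thm-KG}
Let $\Gamma$ be the union of the hyperbolas $\Gamma_\varepsilon$, $\varepsilon\in S$, where $S\subset\R\setminus\{0\}$ is finite and nonempty, and let $\Lambda$ be a lattice-cross. Then $(\Gamma,\Lambda)$ is an HUP if and only if
$$S=\{\varepsilon\},\qquad\{v_1,v_2\}=\{(\alpha,0),(0,\beta)\},\qquad|\alpha\beta\varepsilon|\le1,$$
for some $\varepsilon,\alpha,\beta$. In all other cases, $\Nul(\Gamma,\Lambda)$ has infinite dimension.
\end{thm}

\head{Analytic curves}
The threshold has an explanation in which the hyperbola plays no special role. By an \emph{analytic curve} we mean a one-dimensional real-analytic submanifold of $\R^2$. It need not be closed or connected, and nothing is assumed about its curvature. Its length relative to $\Lambda$ is
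$$\ell(\Gamma)=\int_\Gamma\min\big(|\langle v_1,\diff x\rangle|,|\langle v_2,\diff x\rangle|\big).$$

\begin{thm}\label{thm-length}
If an analytic curve $\Gamma$ forms an HUP with a lattice-cross, then $\ell(\Gamma)\le4$.
\end{thm}

In the situation of Theorem A,
\begin{equation}\label{eq-hyp}
\ell(\Gamma_\varepsilon)=\int_\R\min\big(\alpha,\beta|\varepsilon|t^{-2}\big)\,\diff t=4\sqrt{\alpha\beta|\varepsilon|}.
\end{equation}
So the constant $4$ is best possible, and the critical hyperbola is extremal among all analytic curves. One branch has half this length, which accounts for its threshold as well.

\head{A necessary and sufficient condition}
Let $V$ be the disjoint union of two copies $\T_1,\T_2$ of $\R/2\Z$. For $x\in\Gamma$ and $j=1,2$, put
$$\pi_j(x)=\langle x,v_j\rangle\bmod2\in\T_j,\qquad\chi_j(x)=\e^{\pi\imag\langle x,\xi^j\rangle}.$$
The values of $\widehat\mu$ on $\xi^j+\Z v_j$ are the Fourier coefficients of the image measure $(\pi_j)_*(\chi_j\mu)$. Hence $\widehat\mu$ vanishes on $\Lambda$ if and only if the measure
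$$\partial\mu=(\pi_2)_*(\chi_2\mu)-(\pi_1)_*(\chi_1\mu)$$
on $V$ is zero. A \emph{weight} is an integrable Borel function $\rho\ge0$ on $V$, and the associated length is
$$\ell_\rho(\Gamma)=\int_\Gamma\min_{j=1,2}\rho(\pi_j(x))\,|\langle v_j,\diff x\rangle|.$$

A \emph{splitting} of $\Gamma$ is a pair of Borel functions $p_1,p_2:\Gamma\to\{0,\frac12,1\}$ with $p_1+p_2=1$ almost everywhere and
\begin{equation}\label{eq-split}
\sum_{x\in\pi_j^{-1}(y)}p_j(x)\le1\qquad\text{for a.e. }y\in\T_j,\quad j=1,2.
\end{equation}
Put $E_j=\{p_j>0\}$. If the value $\frac12$ is not taken, a splitting is just a partition of $\Gamma$ into two sets $E_1,E_2$, with $\pi_j$ essentially one-to-one on $E_j$.

The \emph{Gauss-type map} $U$ of a splitting is a partially defined map on the disjoint union of $E_1$ and $E_2$. It takes $x\in E_1$ to the point of $E_2\setminus\{x\}$ which has the same value of $\pi_2$, provided there is exactly one such point. On $E_2$, it is defined in the same way with the indices interchanged. For a pair $\nu=(\nu_1,\nu_2)$ of finite absolutely continuous measures on $E_1$ and $E_2$, we put
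$$\Pop\nu=\big(-\bar\chi_1\,U_*(\chi_1\nu_2),\,-\bar\chi_2\,U_*(\chi_2\nu_1)\big),$$
where mass outside the domain of $U$ is discarded. The following is our main result.

\begin{thm}\label{thm-main}
Let $\Gamma$ be an analytic curve and $\Lambda$ a lattice-cross.

{\rm(a)} Suppose that some weight $\rho$ satisfies
\begin{equation}\label{eq-excess}
\ell_\rho(\Gamma)>\int_V\rho(y)\,\diff y.
\end{equation}
Then $\Nul(\Gamma,\Lambda)$ contains an infinite-dimensional space of compactly supported measures with bounded density.

{\rm(b)} Suppose that $\Gamma$ contains no line segment perpendicular to $v_1$ or $v_2$. Then $\Gamma$ has a splitting if and only if no weight satisfies \eqref{eq-excess}. For any splitting,
$$\Nul(\Gamma,\Lambda)=\{\nu_1+\nu_2:\ \Pop\nu=\nu\}.$$
Thus $(\Gamma,\Lambda)$ is an HUP if and only if $\Gamma$ has a splitting and every fixed point of $\Pop$ has $\nu_1+\nu_2=0$.
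\end{thm}

Theorem \ref{thm-length} is the case $\rho=1$ of part (a). For $\Gamma_1$ and $\alpha=\beta=1$, the sets $E_j=\{|x_j|<1\}$ form a splitting, and $U$ is, up to sign, the map $t\mapsto-1/t\bmod2$ studied in \cite{HM1}. Theorem \ref{thm-main} therefore says that the mechanism found in \cite{HM1} is the only source of uniqueness for analytic curves. Whether a particular $U$ has a finite absolutely continuous invariant measure remains a question of ergodic theory. For the sufficiency in Theorem \ref{thm-KG}, we take the answer from Theorem A.

\head{Smooth curves}
Uniqueness pairs were defined in \cite{HM1} for all smooth curves, and one would like to have Theorem \ref{thm-length} in that generality. It is false there, with any constant.

\begin{thm}\label{thm-smooth}
For each $\epsilon\in(0,1)$ there is a function $\theta\in C^\infty(\R)$ with $|\theta'-1|\le\epsilon$ whose graph forms an HUP with $(\Z\times\{0\})\cup(\{0\}\times\Z)$. This graph has $\ell(\Gamma)=+\infty$.
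\end{thm}

\begin{rem}
The proof of Theorem \ref{thm-main}(a) occupies Sections \ref{sec-graph}--\ref{sec-op}, and combines ideas from several sources. We regard $\mu$ as a flow on a graph, as in the lightning bolt principle of Marshall and O'Farrell \cite{MO}. Condition \eqref{eq-excess} says that a measure-preserving lift of the graph has more edges than vertices, in the sense of Levitt's cost \cite{Le}. The entropy argument of Alon, Hoory, and Linial \cite{AHL} then gives many paths, and hence maps close to the identity. From these we build an expanding map, using Ghys' commutator lemma \cite{Gh} and arguments in the spirit of Nakai \cite{N} and Rebelo \cite{Re}. The last step uses a transfer operator on functions of bounded variation, as is done for the hyperbola in \cite{CHM} and \cite{W}. Splittings are related to the decompositions of Hestir and Williams \cite{HW}. The proof of Theorem \ref{thm-smooth} adapts the idea behind Kun's treeings without circulations \cite{K}.
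\end{rem}

\section{Splittings and their Gauss-type maps}

In this section we prove Theorem \ref{thm-main}(b), apart from its last sentence, which also uses (a). By the hypothesis of (b), the critical points of $\pi_1$ and $\pi_2$ are isolated in $\Gamma$, so both maps have countable fibers.

\head{Existence of a splitting}
If $p_1,p_2$ is a splitting, then every weight has
$$\ell_\rho(\Gamma)\le\sum_j\int_\Gamma p_j\,\rho(\pi_j)\,|\diff\pi_j|\le\int_V\rho\,\diff y.$$
The converse is a matter of duality.

\begin{prop}
If no weight satisfies \eqref{eq-excess}, then $\Gamma$ has a splitting.
\end{prop}

\begin{proof}
Let $K_n$ be increasing compact sets which exhaust the set of points where $\pi_1$ and $\pi_2$ are both regular. For $p\in L^\infty(\Gamma)$ with $0\le p\le1$, put $p_1=p$, $p_2=1-p$, and
$$d_n[p](y)=\sum_{x\in K_n\cap\pi_j^{-1}(y)}p_j(x),\qquad y\in\T_j.$$
The map $p\mapsto d_n[p]\in L^\infty(V)$ is affine and weak-star continuous, so its range is convex and weak-star compact. Suppose the range misses the weak-star closed convex set $\{d\le1\}$. By the Hahn-Banach theorem, there is then a real $\rho\in L^1(V)$ with
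$$\min_p\int_V\rho\,d_n[p]\,\diff y>\sup_{d\le1}\int_V\rho\,d\,\diff y.$$
This forces $\rho\ge0$, and the inequality reads $\ell_\rho(K_n)>\int_V\rho\,\diff y$, which is excluded.

The weak-star compact sets $\{p:d_n[p]\le1\}$ are thus nonempty. They decrease, so they have a common point $p$, and this $p$ satisfies \eqref{eq-split}. Finally, replace the values of $p_j$ above $\frac12$ by $1$, and those below $\frac12$ by $0$. This preserves both \eqref{eq-split} and $p_1+p_2=1$.
\end{proof}

\head{The fixed points of $\Pop$}
We now fix a splitting.

\begin{prop}\label{prop-fix}
We have $\Nul(\Gamma,\Lambda)=\{\nu_1+\nu_2:\Pop\nu=\nu\}$. If $\Pop\nu=\nu$, then $|\nu|$ is $U$-invariant.
\end{prop}

\begin{proof}
Let $\Pop\nu=\nu$. Then $|\nu|\le U_*|\nu|$. Comparing total masses, we see that equality holds and that $\nu$ is carried by the domain of $U$. As $\pi_2\circ U=\pi_2$ on $E_1$, we get $(\pi_2)_*(\chi_2\nu_2)=-(\pi_2)_*(\chi_2\nu_1)$, and similarly for $\pi_1$. So $\partial(\nu_1+\nu_2)=0$.

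Conversely, let $\mu\in\Nul(\Gamma,\Lambda)$. On almost every fiber of $\pi_j$, the numbers $\chi_j\,\diff\mu/|\diff\pi_j|$ are absolutely summable with sum $0$. So no point carries more than half of the mass of $|\mu|$ in its fiber, and \eqref{eq-split} gives $\int p_j\,\diff|\mu|\le\frac12\|\mu\|$. Since $p_1+p_2=1$, equality holds for both $j$. Hence, in almost every fiber of positive mass, the sum of $p_j$ is $1$, and each point with $p_j>0$ carries exactly half of the mass.

There are two possibilities for such a fiber. If one point has $p_j=1$, then all the others have $p_{3-j}=1$, and $U$ maps them to that point. Otherwise, two points have $p_j=\frac12$; they carry all the mass, and $U$ maps each to the other. In both cases, the vanishing of the sum over the fiber is the equation $\Pop\nu=\nu$ on that fiber, for $\nu=(p_1\mu,p_2\mu)$.
\end{proof}

\begin{cor}\label{cor-shift}
Suppose $\Gamma$ has a splitting with values in $\{0,1\}$. Then $\Gamma$ forms an HUP with the unshifted lattice-cross if and only if $U$ has no absolutely continuous invariant probability measure. In that case, $(\Gamma,\Lambda)$ is an HUP for all $\xi^1,\xi^2$.
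\end{cor}

\begin{proof}
The sets $E_1,E_2$ are disjoint, so $\nu_1+\nu_2=0$ only if $\nu=0$. An invariant measure $(\sigma_1,\sigma_2)$ gives the fixed point $(\sigma_1,-\sigma_2)$ in the unshifted case. For any shifts, a nonzero fixed point $\nu$ gives the invariant measure $|\nu|$.
\end{proof}

\section{The graph of a lattice-cross}\label{sec-graph}

\noindent\textbf{Paths and words.}
From here to the end of Section \ref{sec-op}, we assume \eqref{eq-excess}. The integrand of $\ell_\rho$ vanishes at the critical points of $\pi_1$ and $\pi_2$. We can therefore find finitely many disjoint open arcs $A_i\subset\Gamma$, each mapped diffeomorphically by both $\pi_1$ and $\pi_2$, whose union $A$ has $\ell_\rho(A)>\int_V\rho\,\diff y$.

Let $G$ be the graph with vertex set $V$ and edge set $A$, in which the edge $x$ goes from $\pi_1(x)$ to $\pi_2(x)$. Its degrees are bounded. Put
$$\gamma_i=\pi_2\circ(\pi_1|_{A_i})^{-1},$$
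and let $F$ be the free group on the letters $\gamma_i$. A \emph{word} is an element of $F$, written in reduced form. It acts as an analytic diffeomorphism on the open subset of $V$ where the composition makes sense. If an unreduced product is defined at a point, then so is its reduction, with the same value. An \emph{initial part} of a word consists of the letters that are applied first.

The words defined at $y$ correspond to the non-backtracking paths in $G$ that start at $y$. Those which fix $y$ form the fundamental group of $G$ at $y$.

We use some standard facts about $F$. Two noncommuting elements freely generate a free subgroup. The centralizer $C$ of a nontrivial element is cyclic, and $C\cap w^{-1}Cw$ is trivial unless $w\in C$.

\head{Transport of measures}
Let $\nu$ be a measure on the domain of a word $w$. We define measures $\Lop_w\nu$ on $V$ and $\Cop_w\nu$ on $A$, beginning with single letters:
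\begin{align*}
\Cop_{\gamma_i}\nu&=\bar\chi_1\,(\pi_1|_{A_i})^{-1}_*\nu,&\Lop_{\gamma_i}\nu&=(\pi_2)_*(\chi_2\Cop_{\gamma_i}\nu),\\
\Cop_{\gamma_i^{-1}}\nu&=-\bar\chi_2\,(\pi_2|_{A_i})^{-1}_*\nu,&\Lop_{\gamma_i^{-1}}\nu&=-(\pi_1)_*(\chi_1\Cop_{\gamma_i^{-1}}\nu).
\end{align*}
For products, we put $\Lop_{uw}=\Lop_u\Lop_w$ and $\Cop_{uw}=\Cop_u\Lop_w+\Cop_w$. These rules respect cancellation, and they give
\begin{equation}\label{eq-bdry}
\partial\Cop_w\nu=\Lop_w\nu-\nu.
\end{equation}
We identify absolutely continuous measures on $V$ with their densities. Then $\Lop_w\varphi(w(y))$ equals $\varphi(y)/|w'(y)|$ times a smooth unimodular function of $y$.

\head{Families of closed paths}
One case can be settled by linear algebra.

\begin{lem}\label{lem-closed}
If two noncommuting words both act as the identity on some open interval, then the conclusion of Theorem \ref{thm-main}{\rm(a)} holds.
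\end{lem}

\begin{proof}
By analyticity, we may shrink the interval $J$ so that any two initial parts of the two words either agree on $J$ or map $J$ to disjoint sets. For $y\in J$, the two closed paths at $y$ make up a finite connected graph. Its fundamental group is not abelian, so it has more edges than vertices. The combinatorial type of this graph does not depend on $y$, and its edges $x_1(y),\dots,x_m(y)$ are diffeomorphisms of $J$ onto disjoint subarcs of $A$.

For $\mu=\sum_i(x_i)_*(c_i(y)\diff y)$, the equation $\partial\mu=0$ is a linear system $M(y)c(y)=0$. The matrix $M(y)$ is continuous in $y$, with a row for each vertex and a column for each edge. On a subinterval where its rank is constant, there is a continuous solution $c(y)$ without zeros. We may multiply this solution by any bounded function with compact support in the subinterval.
\end{proof}

We therefore \emph{assume from now on that no two noncommuting words act as the identity on a common open interval.}

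\section{Words close to the identity}

\noindent\textbf{Counting paths.}
The next lemma is the only place where \eqref{eq-excess} is used.

\begin{lem}\label{lem-count}
There are $\delta,h>0$ and a compact set $A'\subset A$ with the following property. For each $n$, there is a point $y\in V$ at which at least $\e^{hn}$ words of length $n$ are defined, such that their paths use only edges in $A'$, and all their initial parts $w$ satisfy $\delta^2\le|w'(y)|\le\delta^{-2}$.
\end{lem}

\begin{proof}
We lift $G$ to the vertex set $V\times\R_+$. For $x\in A$ and $\sigma>0$, the lifted edge $(x,\sigma)$ has the endpoints
$$\big(\pi_j(x),\,\sigma/|\pi_j'(x)|\big),\qquad j=1,2,$$
where the derivatives are taken with respect to arc length. On each set $A_i\times\R_+$, both endpoint maps are one-to-one and preserve area. A word $w$ moves $(y,s)$ to $(w(y),s/|w'(y)|)$.

We keep only the vertices in
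$$\Omega=\{(y,s):\ \delta<s<\min(\rho(y),1/\delta)\},$$
and the edges with $x\in A'$ and both endpoints in $\Omega$. The area of $\Omega$ is at most $\int_V\rho\,\diff y$. As $\delta$ decreases to $0$ and $A'$ increases to $A$, the area of the set of edges increases to $\ell_\rho(A)$. So we can fix $\delta$ and $A'$ such that the edges have larger area than the vertices.

Delete all vertices of degree at most $1$, together with their edges, and repeat this indefinitely. At each step, the deleted edges have no more area than the deleted vertices. In the limit, we obtain a graph of positive area in which all degrees are at least $2$ and the mean degree exceeds $2$.

Consider the non-backtracking random walk on this graph: on arrival at a vertex of degree $d$, it leaves along each of the other $d-1$ edges with probability $1/(d-1)$. The normalized area measure on directed edges is stationary for the walk. Given the starting edge, the entropy of the next $n$ steps therefore has mean $nh$, where $h>0$ is the stationary mean of $\log(d-1)$. Hence some edge has at least $\e^{hn}$ continuations of length $n$. These give distinct reduced words, and the bounds on the derivatives hold because the paths stay in $\Omega$.
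\end{proof}

\begin{lem}\label{lem-near}
There is an arc of $V$, which we identify with $(-1,1)$ by an affine change of coordinate, on which two noncommuting words $f,g$ are defined, such that $f,g$ extend holomorphically to the unit disk and differ there from the identity by at most $10^{-3}$.
\end{lem}

\begin{proof}
By compactness, there are $r_0,M>0$ such that if a letter $\gamma$ moves a point $a$ along an edge in $A'$, then $\gamma$ is defined on $(a-r_0,a+r_0)$, extends holomorphically to $|\zeta-a|<r_0$, and satisfies there
$$|\gamma(\zeta)-\gamma(a)|\le|\gamma'(a)|\,|\zeta-a|\,(1+M|\zeta-a|).$$
Take $y$ and the words from Lemma \ref{lem-count}, and put $r=c/n$, where $c>0$ is small and independent of $n$. By induction, each initial part $w$ of length $m$ extends to $|\zeta-y|<r$, with
$$|w(\zeta)-w(y)|\le|w'(y)|\,r\,(1+2M\delta^{-2}r)^m\le2\delta^{-2}r<r_0.$$
The rescaled words $(w(y+r\zeta)-w(y))/r$ are thus bounded by $2\delta^{-2}$ in the unit disk, and their derivatives at $0$ have modulus at least $\delta^2$. By Cauchy's estimates, there is an $r_1\in(0,\frac14)$, independent of $n$, such that
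\begin{equation}\label{eq-inj}
|w(\zeta)-w(\zeta')|\ge\tfrac12\delta^2|\zeta-\zeta'|
\end{equation}
on the disk $D$ of radius $2r_1r$ about $y$.

Put $\tau=10^{-3}r_1\delta^2/2$. The rescaled words lie in a fixed normal family, and $V$ is covered by $O(n)$ arcs of length $\tau r/2$. So we can sort the words into $O(n)$ classes, such that two words of the same class differ by less than $\tau r$ on $D$. Fix $w_0$ in a largest class. For $w$ in that class, \eqref{eq-inj} and Rouch\'e's theorem show that $w_0^{-1}w$ is holomorphic on $|\zeta-y|<r_1r$, and within $10^{-3}r_1r$ of the identity. It is real at real points, where it agrees with the action of the word $w_0^{-1}w$.

We have found at least $\e^{hn}/O(n)$ such elements of $F$, all of length at most $2n$. A cyclic subgroup has at most $4n+1$ elements that short. For large $n$, two of them therefore fail to commute.
\end{proof}

\head{Commutators}
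We write $I=(-\frac12,\frac12)$ in the new coordinate, and put
$$\eta_0=f,\qquad\eta_1=g,\qquad\eta_{k+1}=\eta_k^{-1}\eta_{k-1}^{-1}\eta_k\eta_{k-1}.$$
By induction, $\eta_k$ and $\eta_{k+1}$ never commute in $F$. The first assertion below is a form of Ghys' lemma \cite{Gh}.

\begin{lem}\label{lem-comm}
The words $\eta_k$ are defined on $I$, and tend to the identity uniformly on $|\zeta|<\frac12$. Moreover, every fixed point in $I$ of a nontrivial word is isolated.
\end{lem}

\begin{proof}
Let $a,b$ be holomorphic on $|\zeta|<r$, and within $\epsilon_a$ and $\epsilon_b$ of the identity, where $\epsilon_a,\epsilon_b\le d/10$. On $|\zeta|<r-d/2$, we have $|a'-1|\le2\epsilon_a/d\le\frac15$, and likewise for $b$. Hence $|ab-ba|\le4\epsilon_a\epsilon_b/d$ on $|\zeta|<r-d$. The inverses of $a,b$ are defined on $|\zeta|<r-3d/5$, with Lipschitz constant $\frac54$. It follows that $a^{-1}b^{-1}ab$ is defined on $|\zeta|<r-d$, and is within $7\epsilon_a\epsilon_b/d$ of the identity. Taking $d=2^{-k-1}$ in the step from $k$ to $k+1$, we get by induction
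$$|\eta_k(\zeta)-\zeta|\le4^{1-k}10^{-3},\qquad|\zeta|<\tfrac12+2^{-k},\quad k\ge1.$$

Suppose a word $w\ne1$ has a non-isolated fixed point in $I$. By analyticity, $w$ is the identity near that point, and so is $\eta_k^{-1}w\eta_k$ for large $k$. By our standing assumption, these two words commute. So $\eta_k$ lies in the cyclic centralizer of $w$ for all large $k$, which is impossible.
\end{proof}

\section{Construction of an expanding map}

\noindent\textbf{Distortion.}
Let $\eta$ be an increasing diffeomorphism without fixed points on an interval $K$, and put $X=\eta-\id$. If $y,\eta(y),\dots,\eta^n(y)$ all lie in $K$, we have the classical estimate
\begin{equation}\label{eq-dist}
\bigg|\log\frac{(\eta^n)'(y)\,X(y)}{X(\eta^n(y))}\bigg|\le\var_K\log\eta'.
\end{equation}
Indeed, if $y_i=\eta^i(y)$, then $X(y_{i+1})=\eta'(z_i)X(y_i)$ for some $z_i$ between $y_i$ and $y_{i+1}$. So the logarithm on the left equals $\sum_{i<n}(\log\eta'(y_i)-\log\eta'(z_i))$.

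\head{The return map}
Let $\eta$ be a word with $\eta'>0$ and $\eta(y)>y$ on a compact interval $K\subset I$, and suppose that $K$ contains $J^*=[y_0,\eta^2(y_0)]$. Every point of $K$ is brought into
$$J=[y_0,\eta(y_0))$$
by a bounded number of steps of $\eta$ or $\eta^{-1}$ within $K$. If $H$ is a word which maps $J^*$ increasingly into $K$, we thus obtain a map
$$\Phi:J^*\to J,\qquad\Phi(y)=\eta^{j(y)}H(y).$$
It has finitely many branches, and the word of each branch is defined on the closure of the corresponding interval.

\begin{prop}\label{prop-exp}
We can choose $\eta,H,y_0$ so that $\eta$ and $H$ do not commute in $F$, and $\Phi'\ge3$ on every branch.
\end{prop}

\begin{proof}
There are two cases.

\head{The case of a common fixed point}
Suppose that some $p\in I$ is fixed by $\eta_k$ for all large $k$, and translate the coordinate so that $p=0$. By Lemma \ref{lem-comm}, $\eta_k-\id$ vanishes at $0$ to a finite order $l_k$. For large $k$, the commutator relation gives $l_k\ge2$ and $l_{k+1}\ge l_k+l_{k-1}-1>l_k$. Fix such a $k$, and write $l=l_k$, $m=l_{k+1}$. Choose $a=\eta_k^{\pm1}$ and $\eta=\eta_{k+1}^{\pm1}$ with $a(y)<y<\eta(y)$ for small $y>0$.

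For small $y_0>0$, let $n$ be least with $a^n(y_0)\le y_0/4$, and put $H=a^n$. This word does not commute with $\eta$. As $m>l$, we have $a(y)\le y_0\le y$ on $J^*$, so that $a^n(y_0)\le H(y)\le a^{n-1}(y_0)$. Hence, as $y_0\to0$, we have uniformly on $J^*$
$$y/y_0\to1,\qquad H(y)/y_0\to\tfrac14,\qquad\Phi(y)/y_0\to1.$$
Now apply \eqref{eq-dist} to $a$ and to $\eta$ on $(0,2y_0)$, where the variations tend to $0$. We get $H'(y)\to4^{-l}$ and $(\eta^{j(y)})'(H(y))\to4^m$. So $\Phi'\to4^{m-l}\ge4$, and any small $y_0$ will do.

\head{The remaining case}
Now every point of $I$ is moved by infinitely many $\eta_k$. We first show that some nontrivial word has a fixed point in $I$, by a local form of H\"older's argument for free actions.

Suppose there is no such word. For large $k$, choose $\eta=\eta_k^{\pm1}$ with $\eta(y)>y$ on $[-\frac14,\frac14]$. For $|y|\le\frac15$, define the integer $\iota(y)$ by $\eta^{\iota}(0)\le y<\eta^{\iota+1}(0)$. For $|y|\le\frac1{10}$, define the integer $m$ by $\eta^m(y)\le f(y)<\eta^{m+1}(y)$. Equality can occur only if $\eta^m=f$ in $F$. So $m$ is locally constant in $y$, hence constant, and $\iota(f(y))-\iota(y)\in\{m,m+1\}$. The same applies to $g$, with another integer. It follows that $|\iota(fg(0))-\iota(gf(0))|\le2$, and so
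$$|fg(0)-gf(0)|\le3\max_{|y|\le1/4}|\eta(y)-y|.$$
Letting $k\to+\infty$, we find that $\eta_2$ fixes $0$, a contradiction.

So a word $w\ne1$ fixes a point $p\in I$. Passing to $w^{\pm2}$, we may assume that $w$ is increasing with $p<w(y)<y$ on an interval $(p,p+d]\subset I$. Choose $u=\eta_k^{\pm1}$ with $u(p)\in(p,p+d)$, and a compact interval $B\subset(p,p+d)$ with $u(p)$ in its interior. Uniformly on $B$, we have $w^n\to p$, and also $(w^n)'\to0$ by \eqref{eq-dist}. For large $n$, the word $uw^n$ thus maps $B$ into itself with derivative in $(0,\frac15)$. Its inverse $H$ has a fixed point $q\in I$ with $H'(q)>5$.

For infinitely many $k$, one of the words $\eta=\eta_k^{\pm1}$ has $\eta(q)=q+b$ with $b>0$. Along these $k$, we have $b\to0$, and $\eta'\to1$ uniformly near $q$. Take $y_0=q$ and $K=[q,q+Lb]$, where $L=3H'(q)$. On $K$, we have $\eta(y)-y=b(1+o(1))$. So for large $k$, the word $H$ maps $J^*$ into $K$, and $|j(y)|\le2L$. Consequently, $\Phi'\to H'(q)>5$. Finally, $H$ does not fix $\eta(q)$ when $b$ is small, so $H$ and $\eta$ do not commute.
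\end{proof}

\section{Analysis of the transfer operator}\label{sec-op}

\noindent\textbf{A family of solutions.}
We keep $\eta,H,J,\Phi$ as in Proposition \ref{prop-exp}. Let $J_j\subset J$ be the interval on which $\Phi$ is given by $w_j=\eta^jH$. For $\psi$ in the space $BV(J)$ of functions of bounded variation, extended by $0$ to $V$, put
$$\Lop\psi=\sum_j\Lop_{w_j}(1_{J_j}\psi),\qquad\Cop\psi=\sum_j\Cop_{w_j}(1_{J_j}\psi).$$
Then $\Lop$ is a contraction on $L^1(J)$, and it satisfies the Lasota-Yorke inequality \cite{LY}
$$\var_J\Lop\psi\le\tfrac23\var_J\psi+C\|\psi\|_{L^1}.$$
To see this, note that on each branch $\psi$ is multiplied by a smooth function of modulus at most $\frac13$. The two boundary values of the product are together bounded by its variation on $J_j$ plus a constant times its $L^1$ norm.

Hennion's theorem \cite{He} states that a bounded operator on a Banach space with $\|\Lop\psi\|\le a\|\psi\|+C|\psi|$ and $|\Lop\psi|\le|\psi|$, where $|\cdot|$ is a norm in which the unit ball is precompact, has essential spectral radius at most $a$. Here $a=\frac23$, so the range of $\id-\Lop$ has finite codimension $d_0$ in $BV(J)$.

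Next, choose an open interval $J'\subset J$ on which $j(\eta(y))$ has a constant value $j'$. The word
$$u=\eta^{j'}H\eta$$
is defined on the closure of $J'$, and maps $J'$ into $J$. Call $y\in J'$ \emph{generic} if its component $G_y$ in $G$ is a tree which contains no endpoint of $J'$ or of any $J_j$. The components are countable, and by Lemma \ref{lem-comm} only countably many points of $J'$ are fixed by a nontrivial word. So all but countably many points of $J'$ are generic.

Take generic points $y_1,\dots,y_N$ in distinct components, and consider
$$\varphi=\sum_{i=1}^Nc_i\,1_{\{y\in J':\,y>y_i\}}.$$
For all $c=(c_1,\dots,c_N)$ in a space of dimension at least $N-d_0$, the equation
\begin{equation}\label{eq-psi}
\psi-\Lop\psi=\varphi-\Lop_u\varphi
\end{equation}
has a solution $\psi\in BV(J)$, which we choose to depend linearly on $c$. The measure
$$\mu=\Cop\psi-\Cop_u\varphi$$
has bounded density and compact support in $A$. By \eqref{eq-bdry} and \eqref{eq-psi}, we have $\partial\mu=0$. Since $N$ is arbitrary, Theorem \ref{thm-main}(a) follows once we know that the terms of $\mu$ do not cancel.

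\head{The jumps of the solution}
We detect $\mu$ by following a discontinuity through the graph.

\begin{prop}
If $c\ne0$, then $\mu\ne0$.
\end{prop}

\begin{proof}
Let $c_i\ne0$, and write $y=y_i$. Each vertex $z$ of the tree $G_y$ equals $w(y)$ for a unique word $w$. If $\nu$ is a measure on $V$ with density of bounded variation, let $[\nu](z)$ be the jump at $y$ of the density of $\Lop_{w^{-1}}\nu$, with $\nu$ restricted to a neighborhood of $z$. For an edge $x\in A_k$ of $G_y$, put
$$[\mu](x)=\big[(\pi_1)_*(\chi_1\mu|_{A_k})\big](\pi_1(x)).$$
Let $P(z,z')$ be the function on the edges which is $\pm1$ along the geodesic from $z$ to $z'$, according to orientation, and $0$ elsewhere. If $\nu$ has compact support in the domain of a word $w$, then
\begin{equation}\label{eq-jump}
[\Lop_w\nu](w(z))=[\nu](z),\qquad[\Cop_w\nu]=\sum_z[\nu](z)\,P(z,w(z)),
\end{equation}
and the sum is finite at each edge. For single letters this is immediate from the definitions, and the product rules give the general case.

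As $y$ is generic, the cut-offs at the ends of $J'$ and $J_j$ create no jumps on $G_y$. So by \eqref{eq-psi} and \eqref{eq-jump}, the function $a=[\psi]$, viewed as a collection of point masses on $G_y\cap J$, satisfies
$$a=\Phi_*a+c_i(\delta_y-\delta_{u(y)}).$$
The norm $\sum_w|a(w(y))|/|w'(y)|$ is the sum of the absolute jumps of $\psi$ on $G_y$, so it is finite. The operator $\Phi_*$ has norm at most $\frac13$ with respect to it. Hence
$$a=c_i\sum_{n\ge0}(\delta_{z_n}-\delta_{z_n'}),\qquad z_n=\Phi^n(y),\quad z_n'=\Phi^n(u(y)).$$
The words that take $y$ to $z_n$ and to $z_m'$ have the form
$$W_n=\eta^{j_n}H\cdots\eta^{j_1}H,\qquad W_m'=\eta^{k_m}H\cdots\eta^{k_1}H\,\eta^{j'}H\eta.$$
Recall that $\eta,H$ freely generate a free group. So the vertices $z_n$ are distinct, as are the $z_m'$. In both sequences, consecutive vertices are within some fixed distance $R$ of each other. The tree is locally finite, so $P(y,z_n)$ and $P(y,z_n')$ converge, edge by edge, to two geodesic rays from $y$. By \eqref{eq-jump},
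$$[\mu]=c_i\lim_{n\to+\infty}\big(P(y,z_n)-P(y,z_n')\big).$$

If $\mu=0$, the two rays coincide. Every distant vertex of the common ray is then within distance $R$ of some $z_n$ and of some $z_m'$. So $W_n(W_m')^{-1}$ has length at most $2R$ in $F$, for pairs $(n,m)$ with $n+m$ arbitrarily large. But in terms of $\eta$ and $H$, this product is reduced, since its two factors meet in $H\eta^{-1}H^{-1}$. It contains $H^{\pm1}$ exactly $n+m+1$ times. We have thus found infinitely many elements of $F$ of length at most $2R$, which is absurd.
\end{proof}

This completes the proof of Theorems \ref{thm-length} and \ref{thm-main}.

\section{Necessity of a condition beyond smoothness}

\noindent\textbf{Tilings.}
We turn to Theorem \ref{thm-smooth}. The graph of an increasing diffeomorphism $\theta$ of $\R$ is parametrized by $t\in\R$, with $\pi_1(t)=t\bmod2$ and $\pi_2(t)=\theta(t)\bmod2$. A \emph{chart} of an open interval or arc is a $C^\infty$ map of $[0,1]$ with positive derivative which takes $(0,1)$ bijectively onto it.

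A \emph{tiling} for $\theta$ consists of disjoint open intervals $e\subset\R$ (the tiles), which cover $\R$ up to a null set, and disjoint open arcs $Q\subset V$, with charts $\kappa_e$ and $\kappa_Q$. We require that each map $\pi_j\circ\kappa_e$ is one of the $\kappa_Q$. For $\theta=\id$, the intervals $(2n,2n+2)$ with affine charts give a tiling. If disjoint intervals $D$ with charts $\kappa_D$ cover $(0,1)$ up to a null set, then the charts $\kappa_e\kappa_D$ and $\kappa_Q\kappa_D$ define a finer tiling.

\head{The basic step}
Suppose we are given $\theta$ with a tiling, and a bounded interval $B$. After refining by a fine subdivision of $(0,1)$ into equal parts, we can find a finite union $S$ of tiles for which $S\triangle B$ has measure as small as we please.

Let $\tau$ be a $C^\infty$ diffeomorphism of $[0,1]$, with $\tau(s)>s$ on $(0,1)$, such that $\tau-\id$ vanishes to infinite order at $0$ and $1$. Put
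$$\tilde\theta=\theta\circ\kappa_e\circ\tau\circ\kappa_e^{-1}\quad\text{on each tile }e\subset S,\qquad\tilde\theta=\theta\quad\text{elsewhere}.$$
Then $\tilde\theta$ is smooth, and $\tilde\theta-\theta$ is small in any given $C^n$ norm if $\tau$ is close enough to the identity.

The intervals $D_m=(\tau^m(\frac12),\tau^{m+1}(\frac12))$, $m\in\Z$, cover $(0,1)$ up to a countable set. Give them the charts $\kappa_{D_m}=\tau^m\kappa_{D_0}$, with $\kappa_{D_0}$ affine. Since $\tau\kappa_{D_m}=\kappa_{D_{m+1}}$, the corresponding refinement is a tiling for $\tilde\theta$. Define $\lambda:V\to\Z$ to be $m$ on all the arcs $\kappa_Q(D_m)$, and $0$ elsewhere. With $\pi_2$ now formed from $\tilde\theta$, we have on every new tile
\begin{equation}\label{eq-pot}
\lambda\circ\pi_2-\lambda\circ\pi_1=1_S.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm-smooth}]
Let $B_1,B_2,\dots$ list the bounded intervals with rational endpoints, each infinitely often. Starting from $\theta_0=\id$, we apply the basic step repeatedly. This gives $\theta_n$, $S_n$, $\lambda_n$ with
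$$|S_n\triangle B_n|<1/n,\qquad\|\theta_n-\theta_{n-1}\|_{C^n}\le2^{-n}\epsilon.$$
The limit $\theta$ is $C^\infty$, with $|\theta'-1|\le\epsilon$. The later steps do not change $\theta_n$ at the endpoints of its tiles. So $\theta$ and $\theta_n$ map each of these tiles onto the same interval, and \eqref{eq-pot} holds almost everywhere for $\theta$, $\lambda_n$, $S_n$.

Let $\mu\in\Nul(\Gamma,\Lambda)$, where $\Gamma$ is the graph of $\theta$, and regard $\mu$ as a measure in $t$. Then $(\pi_1)_*\mu=(\pi_2)_*\mu=0$. If $\lambda_n^K$ is the truncation of $\lambda_n$ at $\pm K$, it follows that
$$\int(\lambda_n^K\circ\pi_2-\lambda_n^K\circ\pi_1)\,\diff\mu=0.$$
Almost everywhere, the integrand is bounded by $1$ and tends to $1_{S_n}$ as $K\to+\infty$. Hence $\mu(S_n)=0$ for all $n$. By absolute continuity, $\mu(B)=0$ for every interval $B$ in the list, and so $\mu=0$.
\end{proof}

\section{Conic sections and open problems}

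\noindent\textbf{Hyperbolas.}
We can now return to the Klein-Gordon equation.

\begin{proof}[Proof of Theorem \ref{thm-KG}]
Write $v_j=(a_j,b_j)$. At the point $(t,\varepsilon/t)$ of $\Gamma_\varepsilon$, we have $|\langle v_j,\diff x\rangle|=|a_j-\varepsilon b_jt^{-2}|\,\diff t$. The integral $\ell(\Gamma_\varepsilon)$ diverges at infinity if $a_1a_2\ne0$, and at the origin if $b_1b_2\ne0$. In these cases, Theorem \ref{thm-main}(a) applies with $\rho=1$. Otherwise, we may assume that $v_1=(\alpha,0)$ and $v_2=(0,\beta)$, with $\alpha,\beta>0$. By \eqref{eq-hyp}, the weight $\rho=1$ also works if $\alpha\beta|\varepsilon|>1$.

Suppose next that $S$ has at least two elements. Fix $c>0$ with $\alpha c\le\beta|\varepsilon|$ for all $\varepsilon\in S$. Let $\rho=1$ on $\T_2$. On $\T_1$, let $\rho(\alpha t)=ct^{-2}$ for $\delta<t<1/\alpha$, and $\rho=0$ elsewhere. Each hyperbola contributes at least $\int_{\T_1}\rho\,\diff y$ to $\ell_\rho(\Gamma)$, and this integral exceeds $2$ for small $\delta$. So \eqref{eq-excess} holds.

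There remains the case $S=\{\varepsilon\}$, $\alpha\beta|\varepsilon|\le1$. After a diagonal linear change of variables, $\varepsilon=1$ and $\alpha=\beta\le1$. The sets $E_j=\{|x_j|<1\}$ then give a splitting with values in $\{0,1\}$. The unshifted pair is an HUP by Theorem A, and Corollary \ref{cor-shift} extends this to all shifts.
\end{proof}

\head{The parabola and the ellipse}
By affine invariance, it is enough to consider $x_2=x_1^2$ and the unit circle.

\begin{cor}
A parabola forms an HUP with no lattice-cross. If $v_1,v_2$ are linearly independent, the unit circle forms an HUP with $\Lambda$ if and only if $|v_1|\le1$, $|v_2|\le1$, and the angle between $v_1$ and $v_2$ is an irrational multiple of $\pi$.
\end{cor}

\begin{proof}
On the parabola, $|\langle v_j,\diff x\rangle|=|a_j+2b_jt|\,\diff t$, so $\ell(\Gamma)=+\infty$.

On the circle, let $\rho(y)$ be the largest value of $1/|\pi_j'|$ on the fiber over $y\in\T_j$, and put $\rho(y)=0$ for empty or critical fibers. Then $\ell_\rho(\Gamma)\ge2\pi$. The sum of $1/|\pi_j'|$ over the fiber has integral $2\pi$, and the points of a fiber come in pairs with equal $|\pi_j'|$. So $\int_{\T_j}\rho\,\diff y\le\pi$. The inequality is strict if $|v_j|>1$, since an interval of fibers then contains more than one pair. By Theorem \ref{thm-main}(a), uniqueness requires $|v_1|,|v_2|\le1$.

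In that case, reduction modulo $2$ is essentially one-to-one on the range of $\langle x,v_j\rangle$. So $\widehat\mu$ vanishes on $\xi^j+\Z v_j$ if and only if it vanishes on the line $\xi^j+\R v_j$. It is known that the circle forms an HUP with two intersecting lines exactly when their angle is an irrational multiple of $\pi$ (see \cite{Lev}, and also \cite{Sj}).
\end{proof}

\head{Three open problems}
(a) Let $\Lambda$ be a union of $N\ge3$ progressions with steps $v_j$. Must an analytic curve which forms an HUP with $\Lambda$ satisfy $\int_\Gamma\min_j|\langle v_j,\diff x\rangle|\le2N$? Our proof depends on each edge of $G$ having just two ends.

\noindent(b) Does Theorem \ref{thm-length} hold for measurable subsets of an analytic curve? We have proved it for the relatively open ones.

\noindent(c) Theorems \ref{thm-length} and \ref{thm-smooth} leave a gap in regularity. Is quasianalyticity the dividing line?

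\end{document}
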